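# Uniqueness of the measure of maximal entropy without conjugate points and without visibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold without conjugate points whose fundamental group is acylindrically hyperbolic. We prove that if one measure of maximal entropy of the geodesic flow gives positive weight to the expansive set, then it is the only one. This hypothesis holds if the expansive set has nonempty interior. We do not assume Gromov hyperbolicity, divergence of geodesic rays, residual finiteness, an entropy gap or entropy-expansiveness.

## 1. Results

Throughout, $M=X/\Gamma$ is a closed connected $C^\infty$ Riemannian manifold without conjugate points, with universal cover $X$. We write $\phi_t$ for the geodesic flow, $h$ for its topological entropy, and MME for "measure of maximal entropy". For a unit vector $v$ with footpoint $\pi v$ and geodesic $c_v$, put
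$$b_v(x)=\lim_{t\to\infty}\big(d(x,c_v(t))-t\big),\qquad B_v=b_v+b_{-v}.$$
Let $W^s(v)$ and $W^u(v)$ be the graphs of $-\nabla b_v$ and $\nabla b_{-v}$. We use three invariant sets.

- The *expansive set* $\mathcal E$ consists of those $v$ for which $W^s(v)\cap W^u(v)$ is the orbit of $v$.
- The *regular set* $\mathcal R\supset\mathcal E$ consists of those $v$ for which this holds locally: all critical points of $B_v$ near $\pi v$ lie on $c_v$.
- The set $\mathcal R_1$ consists of those $v$ at which the two Green bundles are transverse.

### Previous results

Climenhaga, Knieper and War [CKW] proved uniqueness of the MME, with mixing, full support and equidistribution of closed geodesics, under four hypotheses:

- (H1) $M$ carries a metric of negative curvature.
- (H2) Distinct geodesic rays from a point of $X$ diverge.
- (H3) $\Gamma$ is residually finite.
- (H4) $\sup\{h_\nu:\nu(\mathcal E)=0\}<h$.

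The best later results that I know are the following.

- Mamani and Ruggiero [MR] prove uniqueness assuming that $\Gamma$ is hyperbolic, (H2) and (H4). They can replace (H4) by continuity of the Green bundles together with a hyperbolic closed geodesic. Wu [W] proves the Bernoulli property in these settings.
- Knieper [K25] assumes that $\Gamma$ is hyperbolic, (H2), (H3), and one further condition. Either *every* MME gives positive measure to $\mathcal E$, or $\mathcal E$ has nonempty interior and the flow is entropy-expansive at a large scale.

All these results need hyperbolicity of $\Gamma$ and (H2), which together say that $X$ is a visibility manifold. Whether (H2) always holds is open in dimension at least three. Beyond hyperbolic groups, uniqueness was known for rank one manifolds of nonpositive curvature [K98] or without focal points [LWW].

### The new result

An action on a metric space is *acylindrical* if for every $r$ there are $L,N$ such that, for any two points at distance at least $L$, at most $N$ group elements move both by at most $r$. A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a geodesic Gromov hyperbolic space. Examples are non-elementary hyperbolic and relatively hyperbolic groups, and the fundamental groups of closed rank one manifolds of nonpositive curvature [O, S].

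**Theorem 1.** *Suppose that $\Gamma$ is acylindrically hyperbolic and that one of the following holds:*

- *(A) some MME gives positive measure to $\mathcal R$;*
- *(B) $\mathcal R\cup\mathcal R_1$ has nonempty interior.*

*Then:*

1. *There is a unique MME $\mu$, and $\mu(\mathcal R)=1$.*
2. *Choose one closed geodesic in each free homotopy class of length at most $T$. The average of their normalized length measures converges to $\mu$ as $T\to\infty$.*
3. *For every invariant probability measure $\nu$, the support of $\mu$ contains $\nu$-almost every regular vector. In particular, $\mu$ has full support if the interior of $\mathcal R\cup\mathcal R_1$ is dense.*
4. *The measure $\mu$ is mixing if $\mathcal R$ has positive Liouville measure, as it does under (B). It is also mixing if $X$ is a visibility manifold.*

For uniqueness and equidistribution, this removes (H2) and (H3) and replaces hyperbolicity by acylindrical hyperbolicity. It also replaces (H4) by a condition on a single MME, which holds for instance if some MME is a hyperbolic measure (Lemma 4.1). Condition (B) removes entropy-expansiveness from [K25]. The uniqueness theorems of [CKW], [MR], [K25] and [K98] are all special cases.

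I do not prove that (A) is automatic in dimension at least three. Mixing and full support are proved only under the conditions in parts 3 and 4. The earlier full support statements for visibility manifolds are neither used nor reproved.

### Method and credits

Sections 3 and 4 make no assumption on $\Gamma$. They show that typical regular geodesics survive sublinear perturbations of their endpoints, and that homotopy classes detect all entropy. Sections 5–7 show by counting that a typical past for one MME and a typical future for another are joined by a typical geodesic.

The gluing in §5 is a standard device; compare [Y, F]. Ding and Yang [DY] prove word-metric relatives of Lemmas 5.1(c) and 5.2(b). Lemma 6.1 is a form of the superlinear divergence of Mathieu and Sisto [MS]. The statements about exponents in Lemma 4.1 go back to [FM, A]. The mixing argument follows Babillot [B] and [CKW].

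## 2. Preliminaries

Two points $x,y\in X$ are joined by a unique geodesic $[x,y]$, which depends smoothly on them. Write $d_y=d(\cdot,y)$, and $\mathbb B(p,r)$ for a closed ball. By Riccati comparison [E73], there is $\Lambda$ with $|\nabla^2d_y|\le\Lambda$ outside $\mathbb B(y,1)$.

Thus if $y_n\to\infty$, a subsequence of $d_{y_n}-d_{y_n}(p)$ converges in $C^1_{\rm loc}$ to a *horofunction* $u$. Its gradient has length one and is $\Lambda$-Lipschitz. The integral curves of $-\nabla u$ are complete geodesics, called *$u$-lines*. Busemann functions are horofunctions, and $b_v\le d_{c_v(t)}-t$ for all $t$.

If $|\nabla u|=1$ and $\sigma$ has unit speed, then
$$\tfrac{d}{dt}\big(u(\sigma(t))+t\big)=\tfrac12|\dot\sigma+\nabla u|^2. \tag{2.1}$$
The function $B_v$ is nonnegative, vanishes on $c_v$, and has $2\Lambda$-Lipschitz gradient. Hence
$$\frac{|\nabla B_v|^2}{4\Lambda}\le B_v\le 2d(\cdot,c_v). \tag{2.2}$$
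Directly from the definition,
$$\liminf_{t\to\infty}d(c_z(t),c_w(t+\tau))=0\quad\Longrightarrow\quad b_z=b_w+\tau. \tag{2.3}$$

Fix $o\in X$ and a bounded Borel fundamental domain $D\ni o$. Put $|g|=d(o,go)$. By Freire–Mañé [FM], $h$ is the exponential growth rate of $\#\{g:|g|\le n\}$. By Newhouse [N], an MME exists. Almost all ergodic components of an MME are MMEs.

For $v\in T^1M$, take its lift with footpoint in $D$, and define $\gamma_n(v)\in\Gamma$ by $c_v(n)\in\gamma_n(v)D$. Then
$$\gamma_{n+m}(v)=\gamma_n(v)\gamma_m(\phi_nv),\qquad |\gamma_n(v)|=|n|+O(1).$$
We identify measures and sets in $T^1M$ with their $\Gamma$-invariant lifts. All sets whose measure we take are analytic or coanalytic, hence measurable.

## 3. Stability of regular geodesics

Call $v\in\mathcal R$ *stable* if there is $r>0$ such that, for each choice of sign,
$$t_n\to\infty,\quad d(y_n,c_v(\pm t_n))=o(t_n)\quad\Longrightarrow\quad d_{y_n}-d_{y_n}(\pi v)\to b_{\pm v}$$
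uniformly on $\mathbb B(\pi v,r)$.

Put $Q_v=B_v+b_v^2$. If $v$ is regular, then $\pi v$ is an isolated zero of $Q_v$.

**Lemma 3.1.** *Let $p=\pi v$ and $0<\theta<1/4$. Let $V\subset\mathbb B(p,1/4)$ be a compact set containing $p$, with $Q_v>3\theta$ on $\partial V$. Suppose that $x,y\notin V$ and that, on $V$,*
$$|d_y-d_y(p)-b_v|\le\theta,\qquad d_x-d_x(p)\ge b_{-v}-\theta.$$
*Then $[x,y]$ contains a point of $V$ at which $Q_v\le3\theta$.*

*Proof.* Put $u=d_y-d_y(p)$ and $F=d_x-d_x(p)+u+u^2$. Then $F(p)=0$ and $F\ge Q_v-3\theta$ on $V$. A minimum point of $F$ on $V$ therefore has $Q_v\le3\theta$, and so is interior. There $\nabla d_x=-(1+2u)\nabla d_y$, with $1+2u>0$. Both gradients have length one, so they are opposite, and the point lies on $[x,y]$. ∎

**Proposition 3.2.** *For every invariant probability measure $\nu$, almost every regular vector is stable.*

*Proof.* By Egorov's theorem, $\mathcal R$ is, up to a null set, a countable union of Borel sets $G\subset T^1M$ with the following property. There is $r\in(0,1/4)$ such that, uniformly over $v\in G$ and $q\in\mathbb B(\pi v,r)$,
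$$|\nabla B_v(q)|\to0\quad\Longrightarrow\quad d(q,c_v)\to0. \tag{3.1}$$
Fix such a $G$. By (2.2), $Q_v(q)\to0$ implies $d(q,\pi v)\to0$ with the same uniformity. So we can choose $\beta\in(0,1)$ and $\theta\in(0,\beta/10)$ such that, for $v\in G$:

- $Q_v>\beta$ on $\partial\mathbb B(\pi v,r)$;
- if $q\in\mathbb B(\pi v,r)$ and $Q_v(q)\le3\theta$, then $d(q,\pi v)\le\beta/10$.

Let $N_v$ be the component of $\pi v$ in $\{Q_v\le\beta\}$. It is compact, lies in $\mathbb B(\pi v,r)$ and contains $\mathbb B(\pi v,\beta/3)$. On its boundary, $Q_v=\beta$. Define
$$\Theta(v,y)=\max_{N_v}|d_y-d_y(\pi v)-b_v|.$$
This function is 2-Lipschitz in $y$. Call $k\in\mathbb N$ *good* for $v$ if $\phi_kv\in G$.

**Claim.** *Let $v\in G$, and let $k_n\to\infty$ be good times. If $d(y_n,c_v(k_n))\ge1$ and $\Theta(\phi_{k_n}v,y_n)\le\theta$, then $\Theta(v,y_n)\to0$.*

Write $c=c_v$, $B=B_v$ and $N_k=N_{\phi_kv}$. Note that $Q_{\phi_kv}=B+(b_v+k)^2$.

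*Step 1. Suppose a geodesic ray $\sigma$ meets $N_k$ for infinitely many good $k$. Then $d(\sigma(s_i),c(t_i))\to0$ for some $s_i,t_i\to\infty$.*

The nondecreasing functions $s+b_v(\sigma(s))$ and $s-b_{-v}(\sigma(s))$ are bounded along the meeting times, and hence bounded. By (2.1), $\int_0^\infty|\nabla B(\sigma(s))|^2ds<\infty$. Since $\nabla B$ is Lipschitz, it tends to zero along $\sigma$. Now apply (3.1) at the meeting points.

*Step 2. The $b_v$-line from any point of $N_0$ meets $N_k$ for every good $k\ge1$.*

Flow $N_0$ along these lines to the level $b_v=-k$. The function $B$ does not increase along them. The image is therefore a connected subset of $\{Q_{\phi_kv}\le\beta\}$ containing $c(k)$.

*Step 3. Let $s<k<t$ with $k$ good. If $d(x,c(s))\le\beta/10$ and $d(z,c(t))\le\beta/10$, then $[x,z]$ meets $N_k$.*

Let $m$ divide $[x,z]$ in the ratio $(k-s):(t-k)$. The triangle inequality gives
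$$b_v(m)\le-k+0.3\beta,\qquad b_{-v}(m)\le k+0.3\beta.$$
As $B\ge0$, we get $|b_v(m)+k|\le0.3\beta$ and $Q_{\phi_kv}(m)\le\beta$. As $x,z$ vary, these points $m$ form a connected set containing $c(k)$. So they lie in $N_k$.

*Step 4. Proof of the Claim.* Suppose $d(q,c(s))<\theta/2$ for some $s\in\mathbb R$. For large $n$,
$$d_q-d_q(c(k_n))\ge d_{c(s)}-(k_n-s)-\theta\ge b_{-\phi_{k_n}v}-\theta.$$
By Lemma 3.1 on $N_{k_n}$, the segment $[q,y_n]$ passes within $\beta/10$ of $c(k_n)$. In particular $y_n\to\infty$.

Let $u$ be any subsequential limit of $d_{y_n}-d_{y_n}(c(0))$. By Step 3, the $u$-line from $q$ meets $N_k$ for every good $k>s$. Step 1 gives $t_i\to\infty$ with
$$u(q)=u(c(t_i))+d(q,c(t_i))+o(1).$$
Since $u(c(t))+t$ is monotone, it follows that
$$u(q)-b_v(q)=\lim_{t\to\infty}\big(u(c(t))+t\big).$$
The right side does not depend on $q$, and the left side vanishes at $c(0)$. Thus $u=b_v$ on the open $\theta/2$-tube about $c$.

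By Steps 2 and 1, the $b_v$-line from any point of $N_0$ enters this tube. There it is tangent to a $u$-line, so it is that $u$-line. Hence $u=b_v$ on $N_0$, which proves the Claim.

*Iteration.* Let $G_L$ be the set of $v\in G$ such that:

- $\Theta(v,c_v(t))\le\theta/2$ for all $t\ge L$;
- if $k\ge L$ is good, $d(y,c_v(k))\ge1$ and $\Theta(\phi_kv,y)\le\theta$, then $\Theta(v,y)\le\theta/2$.

By the Claim, these sets exhaust $G$. Almost every $v\in G_L$ returns to $G_L$ with positive frequency under $\phi_1$. For such $v$ there is $\alpha>0$ such that, for all large $t$, there are return times
$$t/2\ge k_0>k_1>\dots>k_m\ge t/4,\qquad k_i-k_{i+1}\ge L,\qquad m\ge\alpha t.$$

Suppose $d(y,c_v(t))=o(t)$. For large $t$, subdivide $[c_v(t),y]$ by points $y_0=c_v(t),\dots,y_m=y$ with steps at most $\theta/4$. We have $\Theta(\phi_{k_0}v,y_0)\le\theta/2$, and
$$\Theta(\phi_{k_i}v,y_i)\le\theta/2\ \Rightarrow\ \Theta(\phi_{k_i}v,y_{i+1})\le\theta\ \Rightarrow\ \Theta(\phi_{k_{i+1}}v,y_{i+1})\le\theta/2.$$
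Thus $\Theta(\phi_{k_m}v,y)\le\theta$, and the Claim gives $\Theta(v,y)\to0$ as $t\to\infty$. For the other sign, apply this to the image of $\nu$ under $v\mapsto-v$. ∎

For $L\ge1$, let $\mathcal S_{\epsilon,L}$ be the set of $v$ with the following property: if $s,t\ge L$, $d(x,c_v(-s))<s/L$ and $d(y,c_v(t))<t/L$, then $[x,y]$ has a unit tangent vector within $\epsilon$ of $v$. These sets increase with $L$. Lemma 3.1 on small balls, together with $C^1$ convergence of distance functions, gives
$$v\text{ stable}\quad\Longrightarrow\quad v\in\bigcup_L\mathcal S_{\epsilon,L}\quad\text{for every }\epsilon>0. \tag{3.2}$$

**Lemma 3.3.** *Suppose $d(c_z(t),c_w(t))=o(t)$ as $t\to\infty$. There is $\tau\in\mathbb R$ such that*
$$d(\phi_tz,\phi_{t+\tau}w)\le2\epsilon+o(1)$$
*whenever $\phi_tz\in\mathcal S_{\epsilon,L}$, $\epsilon\le1$ and $t>L(1+d(\pi z,\pi w))$. The error tends to zero as $t\to\infty$, independently of $\epsilon$ and $L$.*

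*Proof.* We may assume that arbitrarily large such $t$ exist. Apply the definition of $\mathcal S_{\epsilon,L}$ with $x=\pi w$ and with $y$ very far along $c_w$. We obtain $t'\ge0$ with $d(\phi_tz,\phi_{t'}w)\le\epsilon$. Then $|t-t'|\le d(\pi z,\pi w)+1$ and $|b_w(c_z(t))+t'|\le\epsilon$. So the nondecreasing function $b_w(c_z(t))+t$ has a finite limit $-\tau$, and $|t'-t-\tau|\le\epsilon+o(1)$. ∎

## 4. Homotopy classes detect entropy

Work in a parallel normal frame along $c_v$. Let $A_T$ be the Jacobi tensor with $A_T(0)=\mathrm{Id}$ and $A_T(T)=0$. As $T\to+\infty$, it converges to the stable Green tensor $A=A_v$. This is an invertible cocycle over the flow, and $U=A'A^{-1}$ is a bounded symmetric solution of the Riccati equation. The limit as $T\to-\infty$ is the unstable Green tensor [E73].

Write $A^{-*}=(A^*)^{-1}$ and $\Sigma(T)=\int_0^TA^{-1}A^{-*}dt$. Reduction of order gives $A_T(t)=A(t)(\mathrm{Id}-\Sigma(t)\Sigma(T)^{-1})$, so
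$$A_T'(0)=A'(0)-\Sigma(T)^{-1}. \tag{4.1}$$

**Lemma 4.1.** *Let $\nu$ be ergodic. The top Lyapunov exponent of $A$ is at most zero. If $\nu(\mathcal R_1)=1$, then $\nu$ is hyperbolic. If $\nu$ is hyperbolic, then $\nu(\mathcal R)=1$.*

*Proof.* By (4.1), $\int_0^\infty|A^{-*}(t)\xi|^2dt=\infty$ for every $\xi\ne0$. So the dual cocycle has no negative exponent, which proves the first assertion.

On $\mathcal R_1$, formula (4.1) shows that $\Sigma(T)$ stays bounded as $T\to-\infty$. Hence
$$|\xi|_v^2=\int_{-\infty}^0|A_v^{-*}(t)\xi|^2dt$$
defines a measurable family of norms. The cocycle identity gives $|A_v(1)^*\xi|_v<|\xi|_{\phi_1v}$ for $\xi\ne0$. Apply Birkhoff's theorem along returns to a set on which these norms are uniformly equivalent to the Riemannian norm. It shows that all exponents of $A$ are negative. Thus the flow has $\dim M-1$ negative exponents, and by symplecticity as many positive ones.

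Finally, let $\nu$ be hyperbolic and $v$ typical. The local weak stable Pesin manifold of $v$ [BP] has dimension $\dim M$. It lies in $W^s(v)$ by (2.3). By invariance of domain, it is a neighborhood of $v$ in the graph $W^s(v)$. The same holds on the unstable side. The two Pesin manifolds meet transversally along the orbit, so $v\in\mathcal R$. ∎

Write $H_\nu$ for Shannon entropy.

**Proposition 4.2.** *For every ergodic $\nu$ and every $n\ge1$, we have $H_\nu(\gamma_n)\ge nh_\nu$.*

*Proof.* Let $\lambda_n(v)>0$ be the least Dirichlet eigenvalue of the index form $I$ on $c_v|_{[0,n]}$.

*Step 1: $\lambda_n(v)=e^{-o(n)}$ almost everywhere.* Given $\eta>0$, Lemma 4.1 provides $m$ with $\int\log\|A_v(m)\|\,d\nu<\eta m$. By submultiplicativity, for $s\le t$,
$$\log\|A(t)A(s)^{-1}\|\le\frac1m\int_s^t\log\|A_{\phi_rv}(m)\|\,dr+O(m).$$
By Birkhoff's theorem, this is at most $\eta n$ for all $0\le s\le t\le n$, once $n$ is large. For a normal field $V$ vanishing at both ends,
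$$I(V,V)=\int_0^n|V'-UV|^2,\qquad V(t)=\int_0^tA(t)A(s)^{-1}(V'-UV)(s)\,ds.$$
Hence $\|V\|_2^2\le n^2e^{2\eta n}I(V,V)$. Tangential fields have least eigenvalue $\pi^2/n^2$. This proves Step 1.

*Step 2: the endpoints determine the orbit.* Fix $\eta>0$. Move the endpoints of $c_v|_{[0,n]}$ at speed at most $\epsilon=e^{-3\eta n}$. This gives geodesics $\sigma_r:[0,n]\to X$ for $0\le r\le1$. Let $J_r$ be their variation fields, and $\lambda(r)\in(0,\pi^2/n^2]$ their least Dirichlet eigenvalues.

Subtract from $J_r$ a field with the same boundary values, supported within distance one of the ends, with $C^2$ norm $O(\epsilon)$. Inverting the Jacobi operator gives $\|J_r\|_2\le C\epsilon/\lambda(r)$. The Jacobi equation has bounded coefficients, so also
$$\|J_r\|_{C^1}\le C\epsilon/\lambda(r).$$
If a test field $V$ is parallel in the $r$ direction, differentiating the index form gives
$$|\partial_rI_r(V,V)|\le C\|J_r\|_{C^1}\big(\|V\|_2^2+I_r(V,V)\big).$$
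Thus $\lambda$ is Lipschitz, and $|\lambda'|\le C\epsilon/\lambda$ almost everywhere. The constants do not depend on $n$.

It follows that $\lambda(r)^2\ge\lambda(0)^2-C\epsilon$. By Step 1, $\lambda(r)\ge e^{-\eta n}/2$ for large $n$. Therefore $\sigma_1$ is $Ce^{-2\eta n}$-close to $c_v$ in $C^1$ on all of $[0,n]$.

*Step 3.* Partition $D$ into $O(e^{3\eta n\dim M})$ sets of diameter at most $e^{-3\eta n}$. Let $\zeta_n$ be the partition of $T^1M$ recording $\gamma_n(v)$ and the pieces that contain $c_v(0)$ and $\gamma_n(v)^{-1}c_v(n)$.

By Step 2, for almost every $v$ and any fixed radius, the atom $\zeta_n(v)$ eventually lies in the length-$n$ Bowen ball of that radius about $v$. The Brin–Katok local entropy formula [BK] and Fatou's lemma give $\liminf H_\nu(\zeta_n)/n\ge h_\nu$. On the other hand,
$$H_\nu(\zeta_n)\le H_\nu(\gamma_n)+6\eta n\dim M+O(1).$$
Letting $\eta\to0$ gives $\liminf H_\nu(\gamma_n)/n\ge h_\nu$. By the cocycle identity, $H_\nu(\gamma_n)$ is subadditive. So this limit equals $\inf_n H_\nu(\gamma_n)/n$. ∎

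## 5. Counting

From now on, $\Gamma$ acts acylindrically and non-elementarily on a geodesic hyperbolic space $Y$. It then contains infinitely many independent loxodromic elements [O, Theorem 1.1]. Consequently $h>0$, and all orbits in $\partial Y$ are infinite. For standard facts about hyperbolic spaces, see [BH, III.H].

Fix $y_0\in Y$. For $x\in gD$ and $x'\in g'D$, put $\rho(x,x')=d_Y(gy_0,g'y_0)$. This is an invariant pseudometric on $X$, and $\rho\le C_0(d+1)$ for some $C_0$. Its Gromov products satisfy, for some $\delta$,
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta. \tag{5.1}$$
Write $\|g\|=\rho(o,go)$ and $(g|g')=(go|g'o)_o$. Let $P(T)$ be the number of free homotopy classes of closed geodesics of length at most $T$.

**Lemma 5.1.** *There is $C$ such that:*

- *(a) $\sum_{\|g\|\le k}e^{-h|g|}\le C(k+1)$ for all $k\ge0$;*
- *(b) $C^{-1}e^{hn}\le\#\{g:|g|\le n\}\le Ce^{hn}$ for all $n\ge0$;*
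- *(c) $C^{-1}e^{hT}/T\le P(T)\le Ce^{hT}$ for all large $T$.*

*Proof.* Take independent loxodromics $a_1,a_2,a_3$, and put $F=\{a_1^m,a_2^m,a_3^m\}$ with $m$ large. There is $c$, independent of $m$, such that distinct elements of $F\cup F^{-1}$ have Gromov product at most $c-\delta$. By (5.1), any element of $\Gamma$ has product greater than $c$ with at most one of them.

(a) Given $g,g'$, choose $f\in F$ with $(g^{-1}|f)\le c$ and $(f^{-1}|g')\le c$. Put $g*g'=gfg'$. For large $m$, (5.1) gives
$$\|g*g'\|\ge\|g\|+\|f\|+\|g'\|-4c-2\delta.$$

Suppose that $z=g*g'$, $f$ and $k=\lfloor\|g\|\rfloor$ are given. Then $gy_0$ and $gfy_0$ lie within $c_1$ of two specified points of $[y_0,zy_0]$, at distances approximately $k$ and $k+\|f\|$ from $y_0$. The constant $c_1$ is independent of $m$. So for two solutions $g,\bar g$, the element $g^{-1}\bar g$ moves both $y_0$ and $fy_0$ by at most $2c_1$. For large $m$, acylindricity shows that $z$ and $k$ determine $(g,g')$ up to a bounded number $N_0$ of choices.

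For $s>h$, put $W_k(s)=\sum_{\lfloor\|g\|\rfloor=k}e^{-s|g|}$. On $j$-tuples with all $\lfloor\|g_i\|\rfloor=k$, the product $g_1*(g_2*(\cdots*g_j))$ is at most $N_0^{j-1}$-to-one. With $\ell=\max_F|f|$, this gives
$$W_k(s)^j\le(N_0e^{s\ell})^{j-1}\sum_{z\in\Gamma}e^{-s|z|}.$$
The last sum is finite. Take $j$th roots, let $j\to\infty$, and then let $s\downarrow h$. We obtain $W_k(h)\le N_0e^{h\ell}$ for every $k$, which proves (a).

(b) Put $u_n=e^{-hn}\#\{g:|g|\le n\}$. Cutting geodesics gives $u_n\le Cu_ku_{n-k}$ for $0\le k\le n$. Fekete's lemma then gives the lower bound.

Since $\|g\|\le C_0(|g|+1)$, part (a) gives
$$\sum_{k=0}^nu_k\le C\sum_{|g|\le n}e^{-h|g|}\le C'(n+1).$$
Hence $u_k+u_{n-k}\le2C'$ for some $k\le n$. So $u_n\le Cu_ku_{n-k}$ is bounded.

(c) The upper bound follows from (b). For the lower bound, given $g$, choose $f,f'\in F$ with $(f^{-1}|g)\le c$ and $((fg)^{-1}|f')\le c$. Put $z=fgf'$. Then
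$$(z|f)\ge\|f\|-2c,\qquad (z^{-1}|f'^{-1})\ge\|f'\|-2c.$$
For large $m$, it follows that $(z|z^{-1})\le c+\delta$. So $L_z=\bigcup_jz^j[y_0,zy_0]$ is a quasi-geodesic through $y_0$ that passes near $fy_0$, with constants independent of $m$ and $g$.

Suppose that $\bar z=k^{-1}zk$ is also of this form, with first factor $\bar f$. Then $kL_{\bar z}$ and $L_z$ have the same endpoints. So $ky_0$ and $k\bar fy_0$ are uniformly close to $L_z$. After multiplying $k$ on the left by a power of $z$, the point $ky_0$ is uniformly close to $[y_0,zy_0]$.

Up to an error independent of $m$, this leaves $O(\|z\|)$ positions for the pair $(ky_0,k\bar fy_0)$. By acylindricity there are $O(\|z\|)$ choices of $k$. Thus the elements $g$ with $|g|\le T$ produce at least $e^{hT}/(CT)$ conjugacy classes, each of length at most $T+2\ell$. ∎

*Remark.* The proof of (b) applies verbatim to any word metric on a finitely generated acylindrically hyperbolic group. Purely exponential growth in that generality is listed as unknown in [DY].

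**Lemma 5.2.** *Let $\mu_-,\mu_+$ be ergodic MMEs.*

- *(a) On a set of $\mu_-\times\mu_+$-measure at least $p>0$, the pair $(\gamma_{-k}(v),\gamma_l(w))$ takes at least $C^{-1/p}e^{h(k+l)}$ values, for all integers $k,l\ge0$.*
- *(b) For each ergodic MME there is $\kappa>0$ such that $\rho(c_v(0),c_v(\pm t))/t\to\kappa$ almost everywhere.*

*Proof.* (a) By Proposition 4.2 and invariance, the pair has entropy at least $h(k+l)$. By Lemma 5.1(b), it takes at most $Ce^{h(k+l)}$ values in total. If it takes $q$ values on a set of measure $p'\ge p$, then
$$h(k+l)\le\log2+p'\log q+(1-p')\big(h(k+l)+\log C\big).$$
This proves (a).

(b) The limit exists and is constant by Kingman's theorem. Suppose it is zero, and fix $\epsilon>0$. By (a) with $k=0$ and $p=1/2$, for every large $n$ there are at least $C^{-2}e^{hn}$ elements with $|g|=n+O(1)$ and $\|g\|\le\epsilon n$. Summing over $n\le N$ gives
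$$\sum_{\|g\|\le\epsilon N}e^{-h|g|}\ge c'N$$
for large $N$, with $c'>0$ independent of $\epsilon$. For small $\epsilon$, this contradicts Lemma 5.1(a). ∎

## 6. Tracking

**Lemma 6.1.** *For every $K$ there is $R$ with the following property. Let $\tau=(\cdot|q)_p$, where $p,q\in X$, and let $J$ be a compact interval of length $|J|\ge R$. Suppose two paths in $X$, of length at most $K|J|$, both start in $\{\tau\le\min J\}$ and end in $\{\tau\ge\max J\}$. Then they contain points $x$ and $x'$, respectively, with $\tau(x)\in J$ and $d(x,x')\le R$.*

*Proof.* Acylindricity has the following consequence. For every $r$ there is $L$ such that, for every $r'$, the conditions
$$\rho(x,x'),\rho(y,y')\le r,\qquad\rho(x,y)\ge L,\qquad d(x,y),d(x',y')\le r' \tag{6.1}$$
bound $d(x,x')$. To see this, take $x\in D$, $y\in aD$, $x'\in gD$ and $y'\in ga'D$. There are finitely many choices for $(a,a')$. If $g$ and $\bar g$ work for the same choice, then $\bar gg^{-1}$ moves $y_0$ and $ay_0$ by at most $2r$. So there are finitely many $g$.

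Sample the two paths at steps of length at most one. At each step, $\tau$ changes by at most $2C_0$. Put
$$\ell=2C_0+\delta+1,\qquad m=\lfloor|J|/\ell\rfloor,\qquad l_i=\min J+i\ell\quad(0\le i\le m).$$
Let $x_i,x_i'$ be the first sample points on the two paths at which $\tau\ge l_i$. At these points $\tau\le l_i+2C_0$. Put $e_i=d(x_i,x_{i+1})+d(x_i',x_{i+1}')$. Then $\sum e_i\le K_1m$, where $K_1=4K\ell$.

Since $\tau(x_{i+1})>\tau(x_i)+\delta$, inequality (5.1) gives $(x_i|x_{i+1})_p\le\tau(x_i)+\delta$. Hence
$$\rho(p,x_i)\le\tau(x_i)+\delta+\rho(x_i,x_{i+1}).$$
The same holds for $x_i'$. Also $(x_i|x_i')_p\ge l_i-\delta$. Combining these estimates,
$$\rho(x_i,x_i')\le C_0e_i+6C_0+4\delta.$$

Take $r=10C_0K_1+6C_0+4\delta$, the corresponding $L$, and an integer $j$ with $j\ell-2C_0\ge L$. Each of the three conditions
$$e_i\le10K_1,\qquad e_{i+j}\le10K_1,\qquad e_i+\dots+e_{i+j-1}\le10jK_1$$
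fails for at most $m/10$ indices $i<m-j$. If $m\ge2j$, some $i$ satisfies all three. Apply (6.1) with $x=x_i$, $x'=x_i'$, $y=x_{i+j}$ and $y'=x_{i+j}'$. ∎

A family of geodesic rays is *uniformly progressive* if $\rho(c(0),c(t))/t$ converges uniformly to some $\kappa>0$. For such a family,
$$(c(s)|c(t))_{c(0)}=\kappa s+o(s),\quad\text{uniformly in }c\text{ and in }t\ge s. \tag{6.2}$$
The upper bound is immediate. For the lower bound, apply the chain inequality
$$e^{-\alpha(x_0|x_m)}\le C\sum_i e^{-\alpha(x_i|x_{i+1})},$$
valid for small $\alpha>0$, to unit steps along $c|_{[s,t]}$. In particular, each ray has an endpoint in $\partial Y$.

Call two rays $c_-,c_+$ *$a$-opposite* if
$$(c_-(s)|c_+(t))_{c_\pm(0)}\le a\quad\text{for all }s,t\ge a\text{ and both base points}.$$
Two progressive rays are $a$-opposite for some $a$ exactly when their endpoints differ.

Fix $a$ and two uniformly progressive families, with drifts $\kappa_\pm$. Put $\epsilon_0=\min\{1,\kappa_-/C_0,\kappa_+/C_0\}/10$.

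**Lemma 6.2.** *For $0<\epsilon\le\epsilon_0$ and $K\ge1$ there is $n_0(\epsilon,K)$ with the following property. Let $c_\pm$ be $a$-opposite rays from the two families, and put $\Delta=d(c_-(0),c_+(0))$. Suppose that*
$$n\ge\max\{n_0(\epsilon,K),\Delta/K\},\qquad s_\pm\in[n,Kn],\qquad d(x_\pm,c_\pm(s_\pm))\le\epsilon n.$$

- *(a) For any $t_\pm\in[n/4,s_\pm-n/2]$, the segment $[x_-,x_+]$ passes within $\epsilon n/4$ of $c_-(t_-)$ and then of $c_+(t_+)$.*
- *(b) If $K'\ge1$ and $\max\{n_0(\epsilon,K'),\Delta/K'\}\le t\le n/2$, it passes within $\epsilon t$ of $c_-(t)$ and then of $c_+(t)$.*

*Proof.* (a) Put $\kappa=\kappa_+$ and $\tau=(\cdot|c_+(s_+))_{c_+(0)}$. By (6.2), $\tau(c_+(t))=\kappa t+o(n)$ on $[0,s_+]$. The hypotheses also give
$$\tau(x_-)\le\kappa n/10+O(1),\qquad\tau(x_+)\ge\kappa(s_+-n/10)-o(n).$$
Apply Lemma 6.1 to $c_+|_{[0,s_+]}$ and $[x_-,x_+]$, both of length at most $5Kn$, with
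$$J=[\kappa(t_+-\epsilon n/10),\ \kappa(t_++\epsilon n/10)].$$
It gives $x_+'\in[x_-,x_+]$ within $\epsilon n/10+o(n)$ of $c_+(t_+)$. Repeat the argument for $c_-$ and the subsegment from $x_+'$ to $x_-$.

(b) Choose $j\ge0$ with $2^jt\in[n/4,n/2]$, and apply (a) with $t_\pm=2^jt$. Then apply (a) another $j$ times to the resulting subsegments, with constant $K'$, halving the scale each time. ∎

## 7. Joining a typical past to a typical future

Write $v^\pm\in\partial Y$ for the endpoints of $c_v$, when they exist. A vector $z\in T^1X$ is a *bridge* from $v$ to $w$ if, as $t\to\infty$,
$$d(c_z(-t),c_v(-t))=o(t),\qquad d(c_z(t),c_w(t))=o(t).$$

**Proposition 7.1.** *Let $\mu_\pm$ be ergodic MMEs, and let $Z\subset T^1M$ be a Borel set with $\mu_-(Z)=1$. For $\mu_-\times\mu_+$-almost every pair $(v,w)$ in $T^1X\times T^1X$ with $v^-\ne w^+$, there is a bridge from $v$ to $w$ in $Z$.*

*Proof.* Suppose not. By Lemma 5.2(b) and Egorov's theorem, there is a compact set $E$ of pairs with no bridge in $Z$, of measure $p>0$, on which:

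- $\pi v\in D$ and $\pi w\in gD$, for a fixed $g$;
- the rays $t\mapsto c_v(-t)$ and $t\mapsto c_w(t)$ form uniformly progressive families;
- the two rays of each pair are $a$-opposite, for a fixed $a$.

The integer $N$ will be fixed below. The constants $c_1$, $C_1$ and those in $O(1)$ depend on $E$, but not on $N$ or $n$.

Choose a compact set $Z_0\subset Z$ with $\mu_-(Z_0)>1-p/(2N)$. For $n\in\mathbb N$, let
$$E_n=\{(v,w)\in E:\phi_{-jn}v\in Z_0\text{ for }1\le j\le N\}.$$
This set has measure at least $p/2$. For $1\le i\le N$, put $m_i=(N+1-i)n$ and
$$\sigma_i(v,w)=[\gamma_{-in}(v)o,\ g\gamma_{m_i}(w)o],\qquad\Phi_i(v,w)=\gamma_{-in}(v)^{-1}g\gamma_{m_i}(w).$$

*Step 1: a coincidence.* For large $n$, apply Lemma 6.2(b) with $K=N$, $K'=1$ and $\epsilon=\epsilon_0$. It shows that $\sigma_i(v,w)$ passes within $O(1)$ of $\pi v$.

So $\gamma_{-in}(v)^{-1}o$ lies within $O(1)$ of the point at distance $in$ along $[o,\Phi_io]$. Hence $\Phi_i$ determines $(\gamma_{-in}(v),\gamma_{m_i}(w))$ up to $O(1)$ choices. By Lemma 5.2(a),
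$$\#\Phi_i(E_n)\ge c_1e^{h(N+1)n}.$$
Since $|\Phi_i|\le(N+1)n+O(1)$, Lemma 5.1(b) shows that the union of these $N$ sets has at most $C_1e^{h(N+1)n}$ elements.

Fix $N>C_1/c_1$. For every large $n$, two of the sets intersect. Thus there are $i<j$, a pair $(v,w)\in E_n$, and a $\Gamma$-translate $(v',w')$ of a pair in $E_n$, for which the corresponding segments $\sigma_i$ and $\sigma_j$ coincide. Call this segment $\sigma$.

*Step 2: an approximate bridge.* Put $k=(j-i)n$ and $z_n=\phi_{-k}v'\in Z_0$. Then
$$d(c_{z_n}(-in),c_v(-in))=O(1),\qquad c_{z_n}(k)=\pi v'.$$
Let $q\in\sigma$ be the point at distance $m_j$ from its terminal end. By Step 1, $d(q,\pi v')=O(1)$.

Fix $\epsilon\le\epsilon_0$. For large $n$, Lemma 6.2(a) shows that $\sigma$ passes within $\epsilon n/4$ of $c_w(k)$. The distance from $c_w(k)$ to the terminal end is $m_i-k+O(1)=m_j+O(1)$. So $d(q,c_w(k))\le\epsilon n/2+O(1)$, and for large $n$,
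$$d(c_{z_n}(k),c_w(k))\le\epsilon n.$$

Now apply Lemma 6.2(b) to $c_{z_n}|_{[-in,k]}$. This segment passes within $\epsilon t$ of $c_v(-t)$ and then of $c_w(t)$, for all $t\in[t(\epsilon),n/2]$. Here $t(\epsilon)$ is independent of $n$.

In particular, it passes within $O(1)$ of $\pi v$. It does so at a parameter of size $O(1)$, because $d(c_{z_n}(-in),\pi v)=in+O(1)$. Hence the vectors $z_n$ stay in a compact set.

*Step 3: the limit.* Along a subsequence, the pairs converge to some $(v,w)\in E$, and $z_n\to z\in Z_0$. For all large $t$ there are parameters $s_-\le s_+$ with
$$d(c_z(s_-),c_v(-t))=o(t),\qquad d(c_z(s_+),c_w(t))=o(t).$$
The triangle inequality gives $|s_\pm|=t+o(t)$. Since the two rays are opposite, $s_+-s_-\ge\kappa_+t/C_0-o(t)$. So $s_\pm=\pm t+o(t)$. Thus $z$ is a bridge from $v$ to $w$, contradicting the choice of $E$. ∎

Call $(v,w)$ *$Z$-typical* if its two rays are progressive and every pair of translates $(gv,g'w)$ with $gv^-\ne g'w^+$ has a bridge in $Z$. Since $\Gamma$ is countable, almost every pair is $Z$-typical. Translates with distinct endpoints exist because orbits in $\partial Y$ are infinite.

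**Lemma 7.2.** *Fix a $Z$-typical pair $(v,w)$. Let $p_1^\pm,p_2^\pm$ be four points in a ball of radius $T$. There are translates $v_1,v_2$ of $v$, translates $w_1,w_2$ of $w$, and bridges $z_{ij}\in Z$ from $v_i$ to $w_j$, such that $c_{z_{ij}}$ passes within $o(T)$ of $p_i^-$ and then of $p_j^+$, as $T\to\infty$.*

*Proof.* Fix five translates of $w$ with distinct forward endpoints. By cocompactness, near any point $p$ there are five translates whose endpoints have uniformly bounded pairwise Gromov products at $p$. A point of $X\cup\partial Y$ has a large product with at most one of these endpoints. So, given four points, one of the five endpoints has bounded product with all four. The same holds for the backward endpoints of translates of $v$.

First choose $v_i$ based within $O(1)$ of $p_i^-$, with $(v_i^-|p_j^+)_{p_i^-}=O(1)$ for $j=1,2$. Then choose $w_j$ based within $O(1)$ of $p_j^+$, with
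$$(w_j^+|v_i^-)_{p_j^+}=O(1),\qquad(w_j^+|p_i^-)_{p_j^+}=O(1)\qquad(i=1,2).$$

Use (6.2) and the general inequality $(x|y)_{p'}\ge(x|y)_p-(x|p')_p$. At both base points $p_i^-$ and $p_j^+$, the product $(v_i^-|w_j^+)$ is bounded, while $(v_i^-|c_{v_i}(-s))$ and $(w_j^+|c_{w_j}(s))$ tend to infinity uniformly. By (5.1), all four pairs of rays are $a$-opposite, with $a$ independent of $T$.

So the bridges exist. Given $\epsilon\le\epsilon_0$, apply Lemma 6.2(b) to a very long segment of each bridge, with $K'=3/\epsilon$ and $t=\epsilon T$. For large $T$, the bridge passes within $2\epsilon T+O(1)$ of $p_i^-$ and then of $p_j^+$. ∎

## 8. Proof of Theorem 1

### Support, and the implication (B) ⇒ (A)

Let $\mu$ be any ergodic MME, and let $e$ be a stable vector. Apply Lemma 7.2 with $\mu_\pm=\mu$, $Z=\operatorname{supp}\mu$ and $p_i^\pm=c_e(\pm T)$. By (3.2), the bridges have tangent vectors converging to $e$. Hence **the support of every ergodic MME contains every stable vector**.

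Now let $O\subset\mathcal R\cup\mathcal R_1$ be nonempty and open. Apply Lemma 4.1 to the ergodic components of Liouville measure. It shows that Liouville-almost every vector in $O$ is regular, and hence stable by Proposition 3.2. Thus $\mu(O)>0$. Ergodicity and Lemma 4.1 give $\mu(\mathcal R)=1$.

So (B) implies (A). Together with Proposition 3.2, these observations also prove part 3 once uniqueness is known.

### Uniqueness

By (A), there is an ergodic MME $\mu$ with $\mu(\mathcal R)=1$. By Proposition 3.2 and (3.2),
$$\mu(\mathcal S_{\epsilon,L})\to1\quad\text{as }L\to\infty,\text{ for each }\epsilon>0. \tag{8.1}$$
Let $Z$ be the set of vectors whose forward time averages converge to the $\mu$-integral for all continuous functions and for the indicators of all $\mathcal S_{1/k,L}$, with $k,L\in\mathbb N$.

Let $\mu'$ be any ergodic MME. Proposition 7.1, with $\mu_-=\mu$ and $\mu_+=\mu'$, gives $z\in Z$ and a $\mu'$-generic vector $w$ with $d(c_z(t),c_w(t))=o(t)$. By Lemma 3.3 and (8.1), there is $\tau$ such that $d(\phi_tz,\phi_{t+\tau}w)\to0$ along a set of times of density one. Thus $z$ and $w$ have the same time averages, and $\mu'=\mu$. This proves part 1.

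### Closed geodesics

The argument of [CKW, §4.3] derives equidistribution, on a closed manifold without conjugate points, from two inputs. These are uniqueness of the MME and the bounds $C^{-1}e^{hT}/T\le P(T)\le Ce^{hT}$. Part 1 and Lemma 5.1(c) supply them.

We recall the argument. Split the lengths into windows $(t-\epsilon,t]$, with $2\epsilon$ less than the injectivity radius. By the bounds on $P$, we may discard lengths below $T/2$ and windows containing fewer than $t^{-3}e^{ht}$ classes. In each remaining window, the chosen geodesics form a $(t,\epsilon)$-separated set of size $e^{ht-o(t)}$. By the proof of the variational principle, every limit of the associated measures is an MME, and so equals $\mu$. Averaging over the windows proves part 2.

### Mixing

Suppose that $\mu$ is not mixing. Choose a smooth $\varphi$ of mean zero such that $\varphi\circ\phi_t$ does not tend weakly to zero. By [B, Lemma 1], there are $s_n\to\infty$ and a nonconstant $\psi$ such that both sequences $\varphi\circ\phi_{\pm s_n}$ converge weakly to $\psi$ in $L^2(\mu)$.

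Choose $L_n$ with $\mu(\mathcal S_{1/n,L_n})\ge1-2^{-n}$. Pass to a subsequence of $(s_n)$ with $s_n\ge nL_n$. By Borel–Cantelli, for almost every $z$ we have $\phi_{\pm s_n}z\in\mathcal S_{1/n,L_n}$ for all large $n$.

By Banach–Saks, after a further extraction, a subsequence of the Cesàro means of $\varphi\circ\phi_{\pm s_n}$ converges to $\psi$ almost everywhere, for both signs. These means are uniformly Lipschitz along orbits. So they converge along the entire orbit of almost every vector, to a version of $\psi$ that is continuous along that orbit.

Let $Z$ be a Borel set of full measure with these properties. Fix a $Z$-typical pair $(v,w)\in Z\times Z$ for which $t\mapsto\psi(\phi_tv)$ is nonconstant. The group $\Pi$ of periods of this function is discrete.

Let $z\in Z$ be a bridge from $gv$ to $g'w$. Lemma 3.3, applied in both time directions, and (2.3) give $\tau,\tau'$ with
$$\psi(\phi_{t+\tau'}v)=\psi(\phi_tz)=\psi(\phi_{t+\tau}w)\quad\text{for all }t,$$
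$$b_z=b_{g'w}+\tau,\qquad b_{-z}=b_{-gv}-\tau'.$$
By the first line, the numbers $\tau-\tau'$ for all such bridges lie in one coset of $\Pi$. So for four bridges $z_{ij}\in Z$ from translates $v_i$ to translates $w_j$, and any $p\in X$,
$$\chi:=(B_{z_{12}}+B_{z_{21}}-B_{z_{11}}-B_{z_{22}})(p)\in\Pi. \tag{8.2}$$
We contradict discreteness by making $\chi$ positive and arbitrarily small.

*Case 1: $\mathcal R$ has positive Liouville measure.* By Proposition 3.2 and Fubini's theorem, some point $p$ carries uncountably many stable vectors with a common radius $r<1/4$ in the definition of stability. By separability, for one of them, $e_1$, the pair $(b_{e_1},b_{-e_1})$ is a uniform limit on $\mathbb B(p,r)$ of the corresponding pairs for the others.

Given a small $\epsilon>0$, choose $\theta\in(0,1/4)$ with $Q_{e_1}>3\theta$ on $\partial\mathbb B(p,\epsilon)$. Then choose one of these vectors $e_2\ne e_1$ with $|b_{\pm e_2}-b_{\pm e_1}|<\theta/2$ on $\mathbb B(p,r)$.

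Apply Lemma 7.2 with $p_i^\pm=c_{e_i}(\pm T)$. For large $T$, stability and Lemma 3.1 show that all four bridges meet $\mathbb B(p,\epsilon)$. By (2.2), $\chi\le4\epsilon$.

By (3.2), the bridge $z_{ii}$ has tangent vectors converging to $e_i$ as $T\to\infty$. Hence $B_{z_{ii}}(p)\to0$, and
$$\nabla B_{z_{12}}(p)=\nabla b_{-z_{11}}(p)+\nabla b_{z_{22}}(p)\longrightarrow e_1-e_2\ne0.$$
By (2.2), $\chi>0$ for large $T$.

*Case 2: $X$ is a visibility manifold.* Take $Y=X$. Busemann functions normalized at $p$ depend only on their endpoints, and do so continuously [E72]. Thus $B_z(p)=\beta_p(z^-,z^+)$ for a continuous function $\beta_p$ on pairs of distinct boundary points; see also [CKW, §6.1].

For distinct nearby $e_1,e_2\in T^1_pX$, we have $\beta_p(e_i^-,e_i^+)=0$. By (2.2), the sum
$$\beta_p(e_1^-,e_2^+)+\beta_p(e_2^-,e_1^+)$$
is positive. It tends to zero as $e_2\to e_1$. Since $\Gamma$ acts minimally on $\partial X$, we can choose $v_i^-$ and $w_j^+$ arbitrarily close to $e_i^-$ and $e_j^+$. Again $\chi$ is positive and arbitrarily small.

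Both cases contradict (8.2). This proves part 4. ∎
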